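\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{mcor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{Remarks}[theorem]{Remarks}

\newcommand{\G}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\ot}{\mathbin{\bar\otimes}}
\newcommand{\U}{\mathcal U}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\Ad}{\operatorname{Ad}}
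\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title[Absorption for Bernoulli shifts]{An absorption theorem for Bernoulli shifts and the classification of wreath product II$_1$ factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every II$_1$ factor $N$ and every countably infinite group $\G$, the Bernoulli shift of $\G$ with base $N$ is conjugate to the one with base $N\ot R$, where $R$ is the hyperfinite II$_1$ factor. Hence the wreath product $N\wr\G$ does not change when $N$ is replaced by an amplification, even if $N$ has property (T). We also deduce that no wreath product $H\wr \G$ of two infinite groups is $W^*$-superrigid. When $N$ is a finite tensor product of strongly prime factors, for instance the factor of an icc hyperbolic group, nothing else is lost: for an \emph{arbitrary} II$_1$ factor $P$ and infinite group $\La$, we have $N\wr\G\cong P\wr\La$ if and only if $\G\cong\La$ and $N\ot R\cong P\ot R$.
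\end{abstract}

\maketitle

\section{Introduction}

Let $(Q,\tau)$ be a tracial von Neumann algebra and $\G$ a countably infinite group. Left translation of the indices defines an action of $\G$ on the infinite tensor product $Q^{\otimes\G}$, the \emph{Bernoulli shift with base $Q$}. The crossed product $Q\wr\G=Q^{\otimes\G}\rtimes\G$ is the \emph{wreath product} of $Q$ by $\G$, and $Q^{\otimes \G}$ is its \emph{core}. This construction extends the one from group theory: the von Neumann algebra of the restricted wreath product $H\wr\G=H^{(\G)}\rtimes\G$ is $L(H)\wr\G$.

The classification problem asks \emph{how much of the pair $(Q,\G)$ can be read from $Q\wr\G$}. When $Q\neq\mathbb C$ and $\G$ are amenable, Connes' theorem \cite{Co76} identifies $Q\wr\G$ with the hyperfinite II$_1$ factor $R$. Outside this case, Popa's deformation/rigidity theory has shown that the acting group can often be recovered, starting with \cite{Po03,Po04}. For a non-amenable base, Ioana proved that an isomorphism $N\wr\G\cong P\wr\La$ forces $\G\cong\La$ and cocycle conjugacy of the shifts, provided that the II$_1$ factors $N,P$ are weakly rigid, or that they are non-amenable and one of the groups is amenable \cite[Corollaries 0.2 and 0.5]{Io06}. For full bases and arbitrary groups, Isono and Marrakchi recovered the acting group modulo a finite normal subgroup \cite[Theorem D]{IM19}.

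Wreath products also gave the first \emph{$W^*$-superrigid} groups, that is, groups $G$ for which $L(G)\cong L(G_1)$ implies $G\cong G_1$ \cite{IPV10}. Those examples are generalized wreath products. The plain wreath product $H\wr\G$ is not $W^*$-superrigid if $H\neq 1$ is finite abelian and $\G$ is torsion free \cite[Theorem 1.2]{IPV10}, because classical Bernoulli shifts have many algebraic models. That argument does not apply to a base such as a free group or a property (T) group.

These results leave two basic questions open. \emph{Does $N\wr\G$, or at least the Bernoulli shift itself, determine a non-amenable base $N$? Can a plain wreath product become $W^*$-superrigid if its base is rigid enough?} We show that the first question has a negative answer, as does the second for all infinite base groups. For a large class of bases we then determine exactly what is remembered.

\subsection{Statements of main results}
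Two actions of $\G$ are \emph{conjugate} if they are intertwined by a trace preserving isomorphism. Our first result puts no restriction on the infinite group and almost none on the base.

\begin{main}\label{A}
Let $\G$ be a countably infinite group and let $Q$ be a tracial von Neumann algebra with a nonzero direct summand of type II$_1$. Then the Bernoulli shifts of $\G$ with bases $Q$ and $Q\ot R$ are conjugate.

In particular, if $N$ is a II$_1$ factor, then the shifts with bases $N\ot R$ and $N^t$, $t>0$, are all conjugate, and $N\wr\G\cong N^t\wr\G\cong(N\ot R)\wr\G$.
\end{main}

For example, $N=L(\mathbb Z^2\rtimes SL_2(\mathbb Z))$ has trivial fundamental group \cite{Po01}. Its amplifications are thus pairwise non-isomorphic, and they all give the same Bernoulli shift.

The closest earlier flexibility results fall into two groups. The first concerns isomorphisms of shifts with amenable bases of equal entropy; see \cite{Se18} for classical shifts over all infinite groups and \cite{Pr26} for Connes--St{\o}rmer shifts. The second uses a free product decomposition of $\G$. Vaes and Verraedt obtained isomorphisms between Bernoulli crossed products with amenable bases when $\G$ has an infinite amenable free factor \cite{VV14}. Tucker-Drob and Wr\'obel proved that, for a class of groups $\G$ containing the free groups, $H\wr\G$ is orbit equivalent to $(H\times\Sigma)\wr\G$ for all nontrivial $H$ and amenable $\Sigma$ \cite{TW24}. Theorem \ref{A} gives conjugacy of the actions, and it applies equally to property (T) groups and torsion groups.

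The proof rests on the fact that a corner $pQp$ of very small trace still contains arbitrarily many commuting matrix algebras. The copies of $p$ at the various sites form an i.i.d.\ family of rare markers, much as in finitary coding \cite{KS79}. Each site looks for a marker and swaps a matrix subalgebra of its copy of $R$ with one of the matrix algebras under that marker. The swaps commute, so together they define an equivariant automorphism. It hardly moves $Q$, and it moves most of $R$ into $Q^{\otimes\G}$. An approximate intertwining argument, as in McDuff's theorem \cite{Mc70} and \cite[Proposition 2.3.5]{Ro02}, finishes the proof.

For groups we obtain the following consequence.

\begin{mcor}\label{B}
Let $H$ and $\G$ be any countably infinite groups. There are continuum many pairwise non-isomorphic groups $G$ with $L(G)\cong L(H\wr\G)$. In particular, $H\wr\G$ is not $W^*$-superrigid.

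If $H$ is not virtually abelian, then $L(H\wr\G)\cong L((H\times\Sigma)\wr\G)$ for every infinite icc amenable group $\Sigma$. If in addition $H$ and $\G$ are finitely generated, then the groups $G$ can be taken finitely generated.
\end{mcor}

Chifan and Udrea \cite{CU18} studied the groups that have the same factor as $H\wr\G$, for certain property (T) groups $H$ and $\G$. Their description allows an amenable direct summand in the base group, and Corollary \ref{B} shows that such summands do occur.

We next show that Theorem \ref{A} accounts for all isomorphisms within a natural class. Following Isono \cite{Is16}, a II$_1$ factor $K$ is \emph{strongly prime} if for every decomposition $K\ot K_0=T_1\ot T_2$ into II$_1$ factors, a corner of $K$ embeds into $T_1$ or into $T_2$ in the sense of Popa.

\begin{main}\label{C}
Let $N$ be a tensor product of finitely many strongly prime II$_1$ factors and let $P$ be an \emph{arbitrary} II$_1$ factor. For countably infinite groups $\G$ and $\La$ the following are equivalent:
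\begin{enumerate}
\item $N\wr\G\cong P\wr\La$;
\item $\G\cong\La$, and $P\cong N\ot R$ or $P\cong N^t$ for some $t>0$;
\item $\G\cong\La$ and $P\ot R\cong N\ot R$;
\item after identifying $\G$ with $\La$ by some isomorphism, the Bernoulli shifts with bases $N$ and $P$ are conjugate.
\end{enumerate}
\end{main}

By \cite[Theorem C]{Is16}, the strongly prime factors include:
\begin{enumerate}
\item $L(H)$ for every non-amenable, weakly amenable, biexact icc group $H$, in particular for every infinite icc hyperbolic group; and
\item every free product of two diffuse tracial von Neumann algebras.
\end{enumerate}
Thus, for infinite icc hyperbolic groups $H_1,H_2$ and arbitrary infinite groups $\G_1,\G_2$, we have $L(H_1\wr\G_1)\cong L(H_2\wr\G_2)$ exactly when $\G_1\cong\G_2$ and $L(H_1)$ is stably isomorphic to $L(H_2)$.

The sufficiency of condition (3) in Theorem \ref{C} is Theorem \ref{A}. For the necessity we first locate the core, refining the methods of \cite{Io06,IM19}. We then split $N$ off $P$ and show that the remaining tensor factor lies at infinity in the core, so that it is amenable.

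\section{Preliminaries}

\subsection{Notations}
Groups are countable. Von Neumann algebras have separable predual and carry a faithful normal tracial state $\tau$, and isomorphisms preserve the traces. We write $\U(X)$ for the unitary group of $X$, $(X)_1$ for its unit ball, and $E_S$ for the trace preserving conditional expectation onto a subalgebra $S$. If $B=P^{\otimes\La}$ and $J\subseteq\La$, then $B_J=P^{\otimes J}\subseteq B$, $J^c=\La\setminus J$, and $P_j=B_{\{j\}}$.

We often use the following averaging principle. For a unitary representation of a group, the projection of a vector $\xi$ onto the invariant vectors is the element of least norm in the closed convex hull of the orbit of $\xi$. Applying it to $\xi=1$ and the representation $\eta\mapsto\delta(u)\eta u^*$ gives the next lemma.

\begin{lem}\label{average}
Let $S\subseteq X$ be generated by a group of unitaries $\mathcal G$, and let $\delta:S\to X$ be a trace preserving $*$-homomorphism with $\|\delta(u)-u\|_2\leq\ve$ for all $u\in\mathcal G$. Then there is $W\in(X)_1$ with $\|W-1\|_2\leq\ve$ and $\delta(x)W=Wx$ for all $x\in S$. In particular $\|\delta(x)-x\|_2\leq2\ve$ for all $x\in(S)_1$.
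\end{lem}

\subsection{Popa's intertwining techniques}
\begin{theorem}[{\cite[Section 2]{Po03}}]\label{popa}
For von Neumann subalgebras $S,T\subseteq M$ the following are equivalent:
\begin{enumerate}
\item there are projections $p\in S$, $q\in T$, a normal unital $*$-homomorphism $\theta:pSp\to qTq$ and a nonzero partial isometry $v\in qMp$ with $\theta(x)v=vx$ for all $x\in pSp$;
\item there are a normal, possibly non-unital, $*$-homomorphism $\theta:S\to M_n(T)$ and a nonzero partial isometry $v\in M_{n,1}(M)$ with $\theta(x)v=vx$ for all $x\in S$;
\item no sequence $u_n\in\U(S)$ satisfies $\|E_T(xu_ny)\|_2\to0$ for all $x,y\in M$;
\item the bimodule $L^2\langle M,e_T\rangle$ has a nonzero $S$-central vector.
\end{enumerate}
\end{theorem}
When these conditions hold we write $S\prec_M T$.

\subsection{Spectral gap in wreath products}
We use two results of Connes \cite[Theorems 2.1 and 5.1]{Co76} on a II$_1$ factor $P$. First, $P$ is amenable if and only if some multiple of the coarse bimodule $L^2(P)\otimes L^2(P)$ has almost central unit vectors. Second, $P$ is full if and only if $L^2(P)\ominus\mathbb C1$ has no almost central unit vectors. Full II$_1$ factors are non-amenable, and finite tensor products of them are full \cite[Corollary 2.3]{Co76}.

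\begin{lem}\label{gap}
Let $P$ be a II$_1$ factor, $B=P^{\otimes\La}$, $M=B\rtimes\La$ and $j\in\La$.
\begin{enumerate}
\item $B_J'\cap M=B_{J^c}$ for every nonempty $J\subseteq\La$. In particular $B'\cap M=\mathbb C1$.
\item If $P$ is non-amenable, there are a finite set $\mathcal X\subset\U(P_j)$ and $C>0$ such that $\|\xi-E_B(\xi)\|_2^2\leq C\sum_{x\in\mathcal X}\|x\xi-\xi x\|_2^2$ for all $\xi\in L^2(M)$.
\item If $P$ is full, the same holds with $E_{B_{\{j\}^c}}$ in place of $E_B$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $v_h$, $h\in\La$, be the canonical unitaries. On $L^2(B)v_h$ the algebra $P_j$ acts on the left at the site $j$ and on the right at the site $hj$. Hence, as a $P_j$-bimodule, $L^2(M)\ominus L^2(B)$ is a multiple of the coarse bimodule, while $L^2(B)$ is a multiple of $L^2(P_j)$. Since $P$ is diffuse, the coarse bimodule has no nonzero central vector. So $P_j'\cap M=B_{\{j\}^c}$, which gives (1). Parts (2) and (3) follow from Connes' results.
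\end{proof}

\subsection{Tensor factors and partial flips}
Let $X$ be a II$_1$ factor. A subfactor $T$ is a \emph{tensor factor} if $X=T\ot T^c$, where $T^c=T'\cap X$. Let $\pi_T$ be the automorphism of $X\ot X$ that exchanges the two copies of $T$ and fixes the two copies of $T^c$. For tensor factors $S,T$, write $S\sim T$ if there are type I$_\infty$ factors $F_1,F_2$ and a unitary $u\in X\ot F_1\ot F_2$ with $u(S\ot F_1)u^*=T\ot F_1$. This equivalence relation contains unitary conjugacy and implies stable isomorphism. The following facts, which go back to \cite{OP03}, are stated in \cite[Lemma 3.3, Propositions 3.4 and 3.5]{IM19}:
\begin{enumerate}
\item[(F1)] $S\prec_XT$ if and only if $T^c\prec_XS^c$;
\item[(F2)] $S\prec_XT$ if and only if $S\sim D$ for some tensor factor $D$ of $T$;
\item[(F3)] $S\sim T$ if and only if $\pi_S\pi_T$ is inner.
\end{enumerate}

We say that $T$ \emph{avoids} $S$ if there is $w\in\U(X\ot X)$ with $\pi_T(s\otimes1)=w(s\otimes1)w^*$ for all $s\in S$. Part (2) of the next lemma says that a tensor factor lying at infinity is amenable. It is a variant of an argument of Ioana; see \cite[Proposition 4.2]{HU15}, \cite[Lemma 4.4]{Is16} and \cite[Proposition 2.7]{CU18}.

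\begin{lem}\label{tail}
Let $S$ and $T$ be tensor factors of $X$.
\begin{enumerate}
\item $T$ avoids $S$ in each of the following cases: $T$ is finite dimensional; $T\sim D$ for a tensor factor $D$ commuting with $S$; $S\prec_XT^c$.
\item If $X=\bar\bigotimes_{j\in J}T_j$ and every $T_j$ avoids $S$, then $S$ is amenable.
\end{enumerate}
\end{lem}
\begin{proof}
(1) In the first case $\pi_T$ is inner. In the second, $\pi_D$ fixes $S\otimes1$ and we apply (F3). The third case reduces to the second by (F1) and (F2).

(2) If two automorphisms $\pi,\pi'$ are implemented on $S\otimes1$ by $w,w'$, then $\pi\pi'$ is implemented there by $\pi(w')w$. So for each finite $F\subseteq J$, the automorphism $\prod_{j\in F}\pi_{T_j}$ is implemented on $S\otimes1$ by a unitary $w_F$. As $F$ increases to $J$, these automorphisms converge pointwise to the flip. Hence $\|(1\otimes s)w_F-w_F(s\otimes1)\|_2\to0$ for $s\in S$. The $S$-bimodule $L^2(X\ot X)$ with actions $s\cdot\xi\cdot s'=(1\otimes s)\xi(s'\otimes1)$ embeds into a multiple of the coarse bimodule. Thus $S$ is amenable.
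\end{proof}

\subsection{Two lemmas on inner maps}
The first lemma shows that a homomorphism which is almost trivial on the tail of the core is inner on the whole core. We identify $M$ with $M\otimes1$.

\begin{lem}\label{glue}
Let $P$ be a II$_1$ factor, $\La$ an infinite group, $B=P^{\otimes\La}$ and $M=B\rtimes\La$. Let $Z$ be a tracial von Neumann algebra and $\delta:M\to M\ot Z$ a trace preserving $*$-homomorphism. For finite $F\subset\La$ put $\ve(F)=\sup_{x\in\U(B_{F^c})}\|\delta(x)-x\|_2$. If $\inf_F\ve(F)=0$, then there is $V\in\U(M\ot Z)$ with $\delta(b)=VbV^*$ for all $b\in B$.
\end{lem}
\begin{proof}
For $S\subseteq M$, let $t(S)$ be the supremum of $\tau(W^*W)$ over all partial isometries $W\in M\ot Z$ with $\delta(x)W=Wx$ for $x\in S$. These $W$ are the partial isometries in the corner $e_{11}\cC e_{22}$ of the finite von Neumann algebra
\begin{equation}\label{twobytwo}
\cC=\{\operatorname{diag}(\delta(x),x)\mid x\in S\}'\cap M_2(M\ot Z).
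\end{equation}
By comparison theory the supremum is attained, and it is determined by the center-valued traces of $e_{11}$ and $e_{22}$. So it suffices to prove $t(B)=1$.

Lemma \ref{average} and polar decomposition give $t(B_{F^c})\geq1-\ve(F)^2$. Moreover, $t(S)$ is decreasing in $S$, and $t(uSu^*)=t(S)$ for $u\in\U(M)$, as one sees by replacing $W$ with $\delta(u)Wu^*$. Given finite sets $F,F_0$, some canonical unitary $v_h$ conjugates $B_F$ into $B_{F_0^c}$. Hence $t(B_F)=1$ for every finite $F$.

Now fix a finite set $F$ with $hF\neq F$ for all $h\neq e$. Such sets can be taken arbitrarily large: to any finite $F_0$ with $|F_0|\geq2$, add a point outside $F_0F_0^{-1}F_0$. Choose a unitary $V_1$ such that $\delta_1=\Ad(V_1^*)\circ\delta$ is the identity on $B_F$. By Lemma \ref{gap}(1), $\delta_1(B_{F^c})$ lies in $Y:=B_{F^c}\ot Z$. Choose a partial isometry $W$ with $\tau(W^*W)\geq1-\ve(F)^2$ and $\delta_1(x)W=Wx$ for $x\in B_{F^c}$.

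Write $W=\sum_hW_hv_h$ with $W_h\in B\ot Z=B_F\ot Y$. Then $\delta_1(x)W_h=W_h\,v_hxv_h^*$ for $x\in B_{F^c}$. If $h\neq e$, there is $j\notin F$ with $hj\in F$. Take $x_n\in\U(P_j)$ tending weakly to $0$. Since $\delta_1(x_n)\in Y$, while $v_hx_nv_h^*\in B_F$ tends weakly to $0$, approximating $W_h$ by finite sums of elementary tensors gives
\[
\|W_h\|_2^2=\langle\delta_1(x_n)W_h\,v_hx_n^*v_h^*,W_h\rangle\to0 .
\]
Thus $W\in B_F\ot Y$.

Let $\cC_0$ be the commutant of $\{\operatorname{diag}(\delta_1(x),x)\mid x\in B_{F^c}\}$ in $M_2(Y)$. Then $W\in e_{11}(B_F\ot\cC_0)e_{22}$. Since $B_F$ is a factor, $e_{11}$ and $e_{22}$ have the same center-valued traces in $\cC_0$ as in $B_F\ot\cC_0$. So there is a partial isometry $W_0\in Y$ with $\tau(W_0^*W_0)\geq\tau(W^*W)$ and $\delta_1(x)W_0=W_0x$ for $x\in B_{F^c}$. As $W_0$ commutes with $B_F$, we get $\delta(b)V_1W_0=V_1W_0b$ for all $b\in B$. Hence $t(B)\geq1-\ve(F)^2$, and we let $F$ grow.
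\end{proof}

\begin{lem}\label{innerexp}
Let $Q$ be a von Neumann subalgebra of a II$_1$ factor $X$. Assume that there are $c_i\in Q'\cap X$ with $E_Q(x)=\sum_ic_ixc_i^*$ for all $x\in X$, the sum converging in $\|\cdot\|_1$. Then $1$ is a sum of projections $r\in Q'\cap X$ satisfying $rXr=Qr$.
\end{lem}
\begin{proof}
Put $\cD=Q'\cap X$. Since $\sum_ic_ic_i^*=1$, the formula for $E_Q$ shows that $Q=\cD'\cap X$. It is enough to prove that $\cD$ is atomic. Indeed, if $r\in\cD$ is a minimal projection with central support $z$, then $\cD z$ is a matrix algebra and $zXz=\cD z\otimes Qz$, so $rXr=Qr$.

Let $z$ be a central projection of $\cD$ such that $\cD z$ is diffuse, and put $\Phi(x)=zE_Q(x)$. Fix an index $k$ and let $a=zc_k$. Suppose that $\Phi(x)=\sum_lb_lxb_l^*$ for some countable family $(b_l)$ in $X$. Then
\[
\tau(u^*a^*\Phi(u)a)=\sum_l\langle u^*(a^*b_l)u,a^*b_l\rangle\quad\text{for all }u\in\U(X).
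\]
The right side is a coefficient function of the vector $(a^*b_l)_l\in\bigoplus_lL^2(X)$ under conjugation. By the averaging principle, it determines the norm of the invariant part of this vector. As $X$ is a factor, it follows that $\sum_l|\tau(a^*b_l)|^2$ depends only on $\Phi$ and $a$.

Write $z=p_1+\dots+p_n$ with projections $p_j\in\cD$ of trace at most $1/n$. Since the $p_j$ commute with $Q$, both families $(zc_i)_i$ and $(p_jc_i)_{i,j}$ represent $\Phi$. Therefore
\[
\|a\|_2^4\leq\sum_i|\tau(a^*zc_i)|^2=\sum_{i,j}|\tau(a^*p_jc_i)|^2\leq\sum_{i,j}\|p_ja\|_2^2\|p_jc_i\|_2^2\leq\frac{\|a\|^2}{n}.
\]
So $zc_k=0$ for every $k$, and $z=0$.
\end{proof}

\section{Proof of Theorem \ref{A}}

We work inside the larger of the two shifts, with the following notation.

\begin{notation}\label{not3}
Let $Q$ and $\G$ be as in Theorem \ref{A}. Put $\cA=Q^{\otimes\G}$ and $\cM=\cA\ot R^{\otimes\G}=(Q\ot R)^{\otimes\G}$, and let $\sigma$ be the Bernoulli shift on $\cM$. For $b\in Q$ and $d\in R$, we write $b^{(g)}$ and $d^{[g]}$ for their copies at the site $g$. Let $\mathcal G$ be the group of trace preserving automorphisms of $\cM$ that commute with $\sigma$.
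\end{notation}

\begin{prop}\label{swap}
Assume Notation \ref{not3}. Let $D\subset R$ be a unital matrix subalgebra and $\ve>0$. There is $\theta\in\mathcal G$ with $\theta^2=\id$ such that
\begin{enumerate}
\item[a)] $\|\theta(b^{(e)})-b^{(e)}\|_2\leq4\ve$ for all $b\in(Q)_1$;
\item[b)] $\|\theta(d^{[e]})-E_\cA(\theta(d^{[e]}))\|_2\leq\ve$ for all $d\in(D)_1$.
\end{enumerate}
\end{prop}
\begin{proof}
Choose a nonzero projection $p$ in the type II$_1$ summand of $Q$ with $\tau(p)\leq\ve^2$. Then choose $m$ with $(1-\tau(p))^m\leq\ve^2$, and distinct elements $s_1,\dots,s_m\in\G$. Since $pQp$ is of type II$_1$, it contains a unital copy of $D^{\otimes m}$. This gives unital $*$-homomorphisms $\iota_1,\dots,\iota_m:D\to pQp$ with commuting ranges.

Let $(e_{kl})$ be matrix units of $D$. For $g\in\G$ and $1\leq i\leq m$ define
\[
f_{g,i}=\sum_{k,l}\iota_i(e_{kl})^{(gs_i)}e_{lk}^{[g]},\qquad
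q_{g,i}=p^{(gs_i)}\prod_{j<i}\big(1-p^{(gs_j)}\big),\qquad
q_{g,0}=\prod_{j=1}^m\big(1-p^{(gs_j)}\big).
\]
The projections $q_{g,0},\dots,q_{g,m}$ form a partition of unity. One can read $q_{g,i}$ as the event that the first marker seen from $g$ is at $gs_i$. A computation with matrix units gives
\begin{equation}\label{flip}
f_{g,i}^*=f_{g,i},\qquad f_{g,i}^2=p^{(gs_i)},\qquad f_{g,i}\,d^{[g]}f_{g,i}=\iota_i(d)^{(gs_i)}\quad(d\in D).
\end{equation}
Each $f_{g,i}$ commutes with all the projections $p^{(h)}$, $h\in\G$, and hence with all the $q_{h,j}$. So
\[
w_g=q_{g,0}+\sum_{i=1}^mq_{g,i}f_{g,i}
\]
is a self-adjoint unitary. Clearly $\sigma_h(w_g)=w_{hg}$.

\begin{claim}\label{commute}
The unitaries $w_g$, $g\in\G$, commute with each other.
\end{claim}
\noindent\emph{Proof of Claim \ref{commute}}. It suffices to show that $f_{g,i}$ commutes with $f_{h,j}$ when $g\neq h$. Their components in $R^{\otimes\G}$ are at different sites. Their components in $\cA$ are at the sites $gs_i$ and $hs_j$. If these sites coincide, then $i\neq j$, and the ranges of $\iota_i$ and $\iota_j$ commute. $\hfill\blacksquare$
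\vskip0.05in

The unitary $w_g$ is supported on $\{g,gs_1,\dots,gs_m\}$. So an element $x\in\cM$ supported on finitely many sites commutes with all but finitely many $w_g$. By Claim \ref{commute}, the element $\Ad(\prod_{g\in F}w_g)(x)$ is the same for all sufficiently large finite sets $F$; call it $\theta(x)$. This defines a trace preserving involutive automorphism of the $*$-algebra of finitely supported elements, and it commutes with $\sigma$. It therefore extends to an element $\theta\in\mathcal G$.

Let $b\in(Q)_1$ and $b_0=(1-p)b(1-p)$. Then $b_0$ commutes with $p$ and with every $\iota_i(D)$. So $b_0^{(e)}$ commutes with every $w_g$ and is fixed by $\theta$. Since $\|b-b_0\|_2\leq2\|p\|_2\leq2\ve$, we get a).

Let $d\in(D)_1$. Then $d^{[e]}$ commutes with $w_g$ for $g\neq e$, and \eqref{flip} gives
\[
\theta(d^{[e]})=w_ed^{[e]}w_e=q_{e,0}\,d^{[e]}+\sum_{i=1}^mq_{e,i}\,\iota_i(d)^{(s_i)}.
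\]
The last sum lies in $\cA$, and $\|q_{e,0}\|_2^2=(1-\tau(p))^m\leq\ve^2$. This proves b).
\end{proof}

\begin{prop}\label{sequence}
Assume Notation \ref{not3}. There are involutions $\theta_n\in\mathcal G$ such that $\|\theta_n(a)-a\|_2\to0$ for all $a\in\cA$ and $\|\theta_n(y)-E_\cA(\theta_n(y))\|_2\to0$ for all $y\in\cM$.
\end{prop}
\begin{proof}
Let $D_1\subset D_2\subset\cdots$ be unital matrix subalgebras generating $R$. Let $\theta_n$ be given by Proposition \ref{swap} for $D_n$ and $\ve=1/n$. The elements $a\in\cA$ with $\|\theta_n(a)-a\|_2\to0$ form a $\sigma$-invariant, $\|\cdot\|_2$-closed $*$-subalgebra. It contains $Q^{(e)}$, so it equals $\cA$.

The elements $y\in\cM$ with the second property also form a $\sigma$-invariant, $\|\cdot\|_2$-closed $*$-subalgebra. For products, approximate $\theta_n(yy')$ by $E_\cA(\theta_n(y))E_\cA(\theta_n(y'))$. This subalgebra contains $\cA$ and every $D_n^{[e]}$, so it equals $\cM$.
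\end{proof}

\noindent\emph{Proof of Theorem \ref{A}}. Fix $\|\cdot\|_2$-dense sequences $(a_j)$ in $\cA$ and $(y_j)$ in $\cM$. We construct automorphisms $\alpha_n\in\mathcal G$ and finite sets $\mathcal X_n\subset\cA$ by induction, starting from $\alpha_0=\id$ and $\mathcal X_1=\{a_1\}$.

Given $\alpha_{n-1}$ and $\mathcal X_n$, Proposition \ref{sequence} provides an involution $\beta_n\in\mathcal G$ and elements $x_{n,1},\dots,x_{n,n}\in\cA$ with
\[
\|\beta_n(x)-x\|_2\leq2^{-n}\ \ (x\in\mathcal X_n),\qquad
\|\beta_n(\alpha_{n-1}^{-1}(y_j))-x_{n,j}\|_2\leq2^{-n}\ \ (j\leq n).
\]
Put $\alpha_n=\alpha_{n-1}\beta_n$ and $\mathcal X_{n+1}=\mathcal X_n\cup\{a_{n+1},x_{n,1},\dots,x_{n,n}\}$. Since $\beta_n^{-1}=\beta_n$, we obtain
\begin{equation}\label{cauchy}
\|\alpha_n(x)-\alpha_{n-1}(x)\|_2\leq2^{-n}\ \ (x\in\mathcal X_n),\qquad
\|y_j-\alpha_n(x_{n,j})\|_2\leq2^{-n}\ \ (j\leq n).
\end{equation}
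By the first inequality and density, the bounded sequence $\alpha_n(a)$ converges in $\|\cdot\|_2$ for every $a\in\cA$. The limit $\alpha:\cA\to\cM$ is a trace preserving equivariant $*$-homomorphism, so its range is a von Neumann subalgebra. By \eqref{cauchy}, $\|y_j-\alpha(x_{n,j})\|_2\leq2^{1-n}$ for all $n\geq j$. Hence $\alpha$ is onto, and it is the required conjugacy.

The last assertion follows since $N^t\ot R\cong N\ot R^t\cong N\ot R$. $\hfill\square$
\vskip0.08in

\noindent\emph{Proof of Corollary \ref{B}}. The algebra $L(H)$ is of type I if and only if $H$ is virtually abelian \cite{Ka69}.

Suppose that $H$ is not virtually abelian. Then Theorem \ref{A} applies to $Q=L(H)$. For an infinite icc amenable group $\Sigma$ we have $L(\Sigma)\cong R$ by \cite{Co76}, and so $L(H\wr\G)\cong L((H\times\Sigma)\wr\G)$. There are continuum many finitely generated solvable groups $\Sigma_0\neq1$ \cite{Ha54}. For each of them, $\Sigma=\Sigma_0\wr\mathbb Z$ is finitely generated, icc and amenable, and $(H\times\Sigma)\wr\G$ contains $\Sigma_0$. A countable group has only countably many finitely generated subgroups, so we obtain continuum many isomorphism classes. These groups are finitely generated if $H$ and $\G$ are.

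Suppose now that $H$ is virtually abelian. Then $L(H)$ is diffuse and of type I, so $L(H)\cong L(H)\ot L^\infty[0,1]\cong L(H\times\Sigma)$ for every infinite abelian group $\Sigma$. For a set of primes $S$, take $\Sigma_S=\mathbb Z[1/p\mid p\in S]$. It is a direct summand of the abelianization of $(H\times\Sigma_S)\wr\G$. In that abelianization, $S$ is the set of primes dividing the element $1\in\Sigma_S$. So each isomorphism class arises from only countably many sets $S$. $\hfill\square$

\begin{Remarks}
(1) Theorem \ref{A} does not extend to all generalized Bernoulli shifts $\G\curvearrowright Q^{\otimes I}$. If the stabilizer of $i\in I$ has only infinite orbits on $I\setminus\{i\}$, then its fixed point algebra is the copy of $Q$ at $i$, and the base is a conjugacy invariant. The proof above uses that the right translations $g\mapsto gs_i$ commute with the action.

(2) Our method says nothing about finite base groups. We do not know whether $H\wr\G$ can be $W^*$-superrigid for $H$ finite and non-abelian.
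\end{Remarks}

\section{Proof of Theorem \ref{C}}

We first locate the core, for which only fullness of $N$ is needed. Strong primeness is used in Proposition \ref{base}, where we compare the bases.

\begin{notation}\label{not4}
Let $N$ be a full II$_1$ factor, $P$ a II$_1$ factor, and $\G,\La$ infinite groups. Put $A=N^{\otimes\G}$ and $B=P^{\otimes\La}$, and assume that $M=A\rtimes\G=B\rtimes\La$, with canonical unitaries $(u_g)_{g\in\G}$ and $(v_h)_{h\in\La}$. Write $A_0=A_{\{e\}^c}=N_e'\cap M$.

Let $\mathcal X\subset\U(N_e)$ be the finite set given by Lemma \ref{gap}(3). For a vector $\xi$ in an $M$-bimodule put $D(\xi)=(\sum_{x\in\mathcal X}\|x\xi-\xi x\|^2)^{1/2}$. By that lemma there is $\kappa>0$ such that
\begin{equation}\label{sg}
\|y\xi-\xi y\|\leq\kappa D(\xi)\quad\text{for all }y\in\U(N_e)\text{ and }\xi\in L^2(M).
\end{equation}
\end{notation}

The next proof combines Popa's spectral gap argument \cite{Po08}, a dilation of Ioana's tensor length deformation \cite{Io06}, and the passage to normalizers from \cite{Pe06}. The use of the weak containment of $L^2\langle M,e_B\rangle$ in $L^2(M)$ follows \cite{IM19}.

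\begin{prop}\label{intoB}
Assume Notation \ref{not4}. Then $N_e\prec_MB$.
\end{prop}
\begin{proof}
Let $\cH=L^2\langle M,e_B\rangle$. Take $z\in\U(P)$ with $\tau(z)=0$, and let $z_k$ be its copy in $P_k$. For $a,b\in M$ we have $\tau(z_k^*az_kb)\to\tau(E_B(a)b)$ as $k\to\infty$ in $\La$. Indeed, when $a$ and $b$ are of the form $cv_h$ with $c\in B$ finitely supported, equality holds for all but finitely many $k$; the general case follows by approximation. Consequently
\[
\Big\|\sum_ia_iz_kb_i\Big\|_2\to\Big\|\sum_ia_ie_Bb_i\Big\|_\cH
\]
for all finite families $a_i,b_i\in M$. So \eqref{sg} also holds for $\xi\in\cH$.

Suppose that $N_e\nprec_MB$. Then $\cH$ has no nonzero $N_e$-central vector, and the averaging principle turns \eqref{sg} into
\begin{equation}\label{nogap}
\|\xi\|\leq\kappa D(\xi)
\end{equation}
for all $\xi\in\cH$. The same inequality then holds in every multiple of $\cH$.

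Put $P_0=P\ot L^\infty[0,1]$ and $\tilde M=(P\ot P_0)\wr\La\supseteq M$. For $0<t<1$, consider the automorphism of $P\ot P\ot L^\infty[0,1]$ that exchanges the two copies of $P$ over $[0,t]$ and is the identity over $(t,1]$. Applying it at every site and fixing the $v_h$ gives $\alpha_t\in\operatorname{Aut}(\tilde M)$, and $\alpha_t\to\id$ pointwise as $t\to0$.

The map $\Phi_t=E_M\circ\alpha_t|_M$ multiplies $bv_h$ by $(1-t)^n$ if $b$ is an elementary tensor with $n$ entries of trace zero and all other entries equal to $1$. Hence $0\leq\Phi_t\leq1$ on $L^2(M)$. Writing $\zeta_t(x)=\alpha_t(x)-\Phi_t(x)$, we get
\begin{equation}\label{transv}
\|\alpha_t(x)-x\|_2^2=2\langle(1-\Phi_t)x,x\rangle\leq2\langle(1-\Phi_t^2)x,x\rangle=2\|\zeta_t(x)\|_2^2\quad(x\in M).
\end{equation}

The vector $\zeta_t(x)$ lies in $\cK=L^2(\tilde M)\ominus L^2(M)$. Recall that a unitary representation $\rho$ of $\La$ on $H_\rho$ defines an $M$-bimodule $H_\rho\otimes L^2(M)$, with $bv_h\cdot(\eta\otimes\xi)\cdot y=\rho(h)\eta\otimes bv_h\xi y$. The regular representation gives $\cH$, and the shift on $L^2(P_0^{\otimes\La})\ominus\mathbb C1$ gives $\cK$. The latter representation permutes an orthonormal basis with finite stabilizers, so it embeds into a multiple of the regular one. Hence \eqref{nogap} holds on $\cK$.

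\begin{claim}\label{spread}
Let $w\in\U(M)$, and suppose that $\alpha_t$ moves each element of $\mathcal X\cup w\mathcal Xw^*$ by at most $\ve$ in $\|\cdot\|_2$. Then $\|\alpha_t(w)-w\|_2\leq3\kappa|\mathcal X|^{1/2}\ve$.
\end{claim}
\noindent\emph{Proof of Claim \ref{spread}}. Let $x\in\mathcal X$ and $x'=wxw^*$. From $\alpha_t(x')\alpha_t(w)=\alpha_t(w)\alpha_t(x)$ we get $\|x'\alpha_t(w)-\alpha_t(w)x\|_2\leq2\ve$. Projecting onto $\cK$ and multiplying on the left by $w^*$ gives $D(w^*\zeta_t(w))\leq2|\mathcal X|^{1/2}\ve$. Now apply \eqref{nogap} and \eqref{transv}. $\hfill\blacksquare$
\vskip0.05in

Since $A_0$ commutes with $\mathcal X$, Claim \ref{spread} shows that $\alpha_t\to\id$ uniformly on $\U(A_0)$. For $g\neq e$ we have $N_e\subset u_g^*A_0u_g$, so the convergence is uniform on $\U(N_e)$ too. By Lemma \ref{average}, applied to the group $\U(N_e)\U(A_0)$, it is uniform on $(A)_1$. Using Claim \ref{spread} again, it is uniform on the group of unitaries normalizing $A$. By Lemma \ref{average} it is then uniform on $(M)_1$.

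However, for $b=\prod_{k\in F}z_k$ we have $\|\alpha_t(b)-b\|_2^2=2-2(1-t)^{|F|}$, which tends to $2$ as $|F|\to\infty$. This is a contradiction.
\end{proof}

\begin{prop}\label{window}
Assume Notation \ref{not4}. There are $u\in\U(M)$ and a finite set $F\subset\La$ with $uN_eu^*\subseteq B_F$.
\end{prop}
\begin{proof}
We first prove the weaker statement below.

\begin{claim}\label{corner}
$N_e\prec_MB_F$ for some finite set $F$.
\end{claim}
\noindent\emph{Proof of Claim \ref{corner}}. By Proposition \ref{intoB} there are $\theta:N_e\to M_n(B)$ and $v\in M_{n,1}(M)$ as in Theorem \ref{popa}(2). Put $r=vv^*$. On $M_n(M)$ we use the trace $\Tr$ with $\Tr(1)=n$, and we embed $M$ diagonally. Given $\ve>0$, choose a finite set $F$ such that every $\theta(x)$, $x\in\mathcal X$, is within $\ve$ of $M_n(B_F)$ in $\|\cdot\|_2$.

Let $y\in\U(B_{F^c})$. Since $[x,v^*yv]=v^*[\theta(x),y]v$, we have $D(v^*yv)\leq2|\mathcal X|^{1/2}\ve$. By \eqref{sg}, every $a\in\U(N_e)$ satisfies $\|a(v^*yv)a^*-v^*yv\|_2\leq\ve'$, where $\ve'=2\kappa|\mathcal X|^{1/2}\ve$. Taking the inner product with $v^*yv$ and writing $m=vav^*$, we obtain
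\[
|\Tr(m\,ym^*y^*)-\Tr(r\,yry^*)|\leq\ve'.
\]
We now average the pair $(ym^*y^*,yry^*)$ over $y\in\U(B_{F^c})$. By Lemma \ref{gap}(1), the commutant of $B_{F^c}$ in $M_n(M)$ is $M_n(B_F)$. Hence, for all $a\in\U(N_e)$,
\[
\|E_{M_n(B_F)}(vav^*)\|_2^2\geq\|E_{M_n(B_F)}(r)\|_2^2-\ve'\geq\Tr(r)^2/n-\ve'.
\]
For small $\ve$ the right side is positive, and Theorem \ref{popa}(3) gives the claim. $\hfill\blacksquare$
\vskip0.05in

To pass to a unitary we argue as in \cite[Proposition 12]{OP03} and \cite[Corollary 1.6]{Io06}. Take $\theta:pN_ep\to qB_Fq$ and $v$ as in Theorem \ref{popa}(1). Since $N_e'\cap M=A_0$, we have $v^*v=pp'$ for a projection $p'\in A_0$. After shrinking $p$ and $p'$ we may assume that $\tau(p)=1/k$ and $\tau(p')=1/l$ for integers $k,l$.

Let $\cC=\theta(pN_ep)'\cap qMq$ and $r=vv^*\in\cC$. The algebra $r\cC r\cong p'A_0p'$ is a factor. So $\cC z$ is a factor, where $z$ is the central support of $r$ in $\cC$. As $qB_{F^c}\subseteq\cC$, Lemma \ref{gap}(1) gives $z\in B_F$. Fix $j\notin F$ and a projection $f\in P_j$ with $\tau(zf)=\tau(r)$. Then $zf$ is equivalent to $r$ in $\cC z$. Multiplying $v$ on the left by a partial isometry of $\cC$, we may assume that $vv^*=zf$. With $F'=F\cup\{j\}$ we now have $v(pN_ep)v^*=\theta(pN_ep)zf\subseteq B_{F'}$.

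Choose partial isometries $s_i\in N_e$, $t_{i'}\in A_0$ and $w_{ii'}\in B_{F'}$, for $i\leq k$ and $i'\leq l$, with right supports $p$, $p'$ and $vv^*$ respectively, such that in each of the three families the left supports add up to $1$. Then $u=\sum_{i,i'}w_{ii'}vt_{i'}^*s_i^*$ is a unitary with $uN_eu^*\subseteq B_{F'}$.
\end{proof}

\begin{prop}\label{core}
Assume Notation \ref{not4}. Then $A$ and $B$ are unitarily conjugate in $M$.
\end{prop}
\begin{proof}
By Proposition \ref{window} we may assume that $N_e\subseteq B_F$ with $F$ finite. Then $P$ is non-amenable, and $B_{F^c}\subseteq N_e'\cap M\subseteq A$. Put $Q=A\cap B$. Define $\Delta_\G:M\to M\ot L(\G)$ by $\Delta_\G(au_g)=au_g\otimes\lambda_g$ for $a\in A$, where the $\lambda_g$ are the canonical unitaries of $L(\G)$. Define $\Delta_\La:M\to M\ot L(\La)$ in the same way from the second decomposition.

The map $\Delta_\G$ is trivial on $B_{F^c}$. By Lemma \ref{glue} there is a unitary $V\in M\ot L(\G)$ with $\Delta_\G(b)=V(b\otimes1)V^*$ for $b\in B$. It commutes with $Q\otimes1$, hence with $B_{F^c}\otimes1$. By Lemma \ref{gap}(1) we can therefore write $V=\sum_gc_g\otimes\lambda_g$ with $c_g\in Q'\cap B$. Applying $\id\otimes\tau$ gives
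\begin{equation}\label{inner1}
E_A(b)=\sum_gc_gbc_g^*\quad\text{for all }b\in B.
\end{equation}
In particular $E_A(B)\subseteq B$, so \eqref{inner1} is the conditional expectation of $B$ onto $Q$.

Next fix $j\notin F$, and let $\mathcal Y\subset\U(P_j)\subset A$ be the finite set given by Lemma \ref{gap}(2). For finite $J\subset\G$, $x\in\U(A_{J^c})$ and $y\in\mathcal Y$ we have $\|xy-yx\|_2\leq2\|y-E_{A_J}(y)\|_2$. Hence
\[
\sup_{x\in\U(A_{J^c})}\|\Delta_\La(x)-x\otimes1\|_2=\sqrt2\sup_{x\in\U(A_{J^c})}\|x-E_B(x)\|_2\to0\quad\text{as }J\nearrow\G.
\]
By Lemma \ref{glue}, $\Delta_\La$ is implemented on $A$ by a unitary in $M\ot L(\La)$. This unitary commutes with $Q\otimes1$, hence with $N_e\otimes1$, so it lies in $(Q'\cap A)\ot L(\La)$. As before, the conditional expectation of $A$ onto $Q$ has the form $a\mapsto\sum_hd_had_h^*$ with $d_h\in Q'\cap A$.

Applying Lemma \ref{innerexp} to $Q\subseteq B$ and to $Q\subseteq A$, we find projections $r\in Q'\cap B$ and $r'\in Q'\cap A$ with
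\[
rBr=Qr,\qquad r'Ar'=Qr',\qquad r'r\neq0.
\]
Since $A$ and $B$ have trivial relative commutants in $M$, both $r$ and $r'$ are minimal projections of $Q'\cap M$. They are not orthogonal, so there is a partial isometry $v\in Q'\cap M$ with $v^*v=r$ and $vv^*=r'$. It satisfies $v(rBr)v^*=r'Ar'$.

Finally, cut $v$ by a projection of $rBr$ of trace $1/n$. Choose $n$ partial isometries $s_i\in B$ with right support $v^*v$, and $n$ partial isometries $t_i\in A$ with right support $vv^*$, such that $\sum_is_is_i^*=\sum_it_it_i^*=1$. Then $u=\sum_it_ivs_i^*$ is a unitary with $uBu^*=A$.
\end{proof}

\begin{prop}\label{base}
Let $N=K_1\ot\cdots\ot K_n$ with all $K_i$ strongly prime, let $P$ be a II$_1$ factor, and let $\G$ be an infinite group. Assume that $A=N^{\otimes\G}=P^{\otimes\G}$, and that the two Bernoulli shifts $\sigma$ and $\rho$ on $A$ satisfy $\rho_g=\Ad(a_g)\circ\sigma_g$ for some unitaries $a_g\in A$. Then $P\cong N\ot R$ or $P\cong N^t$ for some $t>0$.
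\end{prop}
\begin{proof}
For $K\subseteq N$ and $L\subseteq P$, write $K^{(g)}$ and $L^{[g]}$ for the copies at the site $g$ in the respective decompositions of $A$. Strongly prime factors are full \cite[Proposition 3.7]{Is16}, so the $K_i$ are non-amenable. We construct, by induction on $i=0,\dots,n$, a decomposition into factors $P=S_1\ot\cdots\ot S_i\ot L_i$ and elements $g_1,\dots,g_i\in\G$ such that
\begin{equation}\label{match}
K_l^{(g)}\sim S_l^{[gg_l]}\quad\text{for all }l\leq i\text{ and }g\in\G.
\end{equation}

Start with $L_0=P$, and suppose that step $i-1$ is done. Then $A$ is the tensor product of all the factors $S_l^{[g]}$, $l<i$, and $L_{i-1}^{[g]}$. Put $K=K_i^{(e)}$. By \eqref{match} and Lemma \ref{tail}(1), every $S_l^{[g]}$ with $l<i$ avoids $K$. As $K$ is non-amenable, Lemma \ref{tail}(2) gives $g_i\in\G$ such that $T=L_{i-1}^{[g_i]}$ does not avoid $K$.

By Lemma \ref{tail}(1), $T$ is a II$_1$ factor and $K\nprec_AT^c$. Strong primeness, applied to $K\ot K^c=T\ot T^c$, yields $K\prec_AT$. By (F2) we can write $L_{i-1}=S_i\ot L_i$ with $K\sim S_i^{[g_i]}$. Now apply $\sigma_g$. Since $\sigma_g(S_i^{[g_i]})$ is unitarily conjugate to $\rho_g(S_i^{[g_i]})=S_i^{[gg_i]}$, we obtain \eqref{match} for $l=i$.

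At the end of the induction, $L_n^{[e]}$ commutes with all the $S_l^{[g]}$. By \eqref{match} and Lemma \ref{tail}(1), every $K_l^{(g)}$ avoids $L_n^{[e]}$. Since $A$ is the tensor product of the $K_l^{(g)}$, Lemma \ref{tail}(2) shows that $L_n$ is amenable. So $L_n$ is a matrix algebra or $R$. Each $S_l$ is an amplification of $K_l$, and the conclusion follows.
\end{proof}

\noindent\emph{Proof of Theorem \ref{C}}. The implications (2)$\Rightarrow$(3) and (4)$\Rightarrow$(1) are clear, and (3)$\Rightarrow$(4) follows by applying Theorem \ref{A} to both $N$ and $P$.

Assume (1). The factor $N$ is full, being a finite tensor product of full factors, so we are in the setting of Notation \ref{not4}. By Proposition \ref{core} we may assume that $A=B$. Each $v_h$ then normalizes $A$. Since $A'\cap M=\mathbb C1$, it follows that $v_h=a_hu_{\varphi(h)}$ for unique $a_h\in\U(A)$ and $\varphi(h)\in\G$.

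The map $\varphi:\La\to\G$ is a homomorphism. It is injective because $v_h\notin A$ for $h\neq e$, and it is onto because $A$ and the $v_h$ generate $M$. After identifying $\La$ with $\G$ through $\varphi$, Proposition \ref{base} gives (2). $\hfill\square$

\end{document}
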